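\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\numberwithin{lem}{section}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Resonances in a Strip for Generic Trapping Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a generic form of Ikawa's modified Lax--Phillips conjecture for Dirichlet obstacles of arbitrary shape in $\RR^n$, $n\geq2$. For every finite $k\geq3$, a $C^k$-generic obstacle which traps a ray staying away from tangency has infinitely many resonances in a strip. For obstacles with a bouncing ball ray, in particular for disconnected obstacles, this holds $C^\infty$-generically and with the optimal width of the strip. The proofs use complex deformations of the obstacle in the role of a complex absorbing potential.
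\end{abstract}

\maketitle

\section{Introduction and statement of results}
\label{s:intro}

Lax and Phillips \cite{LP} conjectured that an obstacle which traps light rays has scattering resonances converging to the real axis. Ikawa \cite{Ik83} showed that this fails for two strictly convex bodies -- see also G\'erard \cite{Ge}. He then proposed the \emph{modified Lax--Phillips conjecture} \cite{Ik90}: every trapping obstacle has infinitely many resonances in some strip below the real axis. In this paper we prove this for generic obstacles, assuming only the existence of one trapped ray which keeps away from tangency. No convexity is needed, and nothing is assumed about the other trapped rays.

An \emph{obstacle} is the closure $\OO$ of a bounded open subset of $\RR^n$, $n\geq2$, such that $\Omega=\RR^n\setminus\OO$ is connected. Its boundary is $C^\infty$ unless we say otherwise. Its \emph{resonances} are the poles of the continuation of the Dirichlet resolvent
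\[
R(\lambda)=(-\Delta-\lambda^2)^{-1}:L^2_{\rm comp}(\Omega)\to L^2_{\rm loc}(\Omega)
\]
from $\Im\lambda>0$ through $(0,\infty)$. The conjecture says that, for a trapping obstacle and some $L>0$,
\begin{equation}
\label{e:strip}
\textrm{there are infinitely many resonances with }\ \Re\lambda>1,\ \ \Im\lambda>-L.
\end{equation}

A \emph{ray} is a unit speed curve $x:[0,\infty)\to\overline\Omega$ which is straight in $\Omega$, meets $\partial\OO$ at isolated times, and obeys the law of reflection there. We call it \emph{$\delta$-transversal} if all points at distance less than $\delta$ from $\partial\OO$ have a unique nearest point on $\partial\OO$, and
\begin{equation}
\label{e:transv}
0<\dist(x(s),\OO)<\delta\ \Longrightarrow\ |\partial_s\dist(x(s),\OO)|\geq\delta .
\end{equation}
A bounded ray which is $\delta$-transversal for some $\delta>0$ is \emph{transversally trapped}. Every periodic ray without tangencies has this property.

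A \emph{bouncing ball ray} is a segment $\gamma$, with interior in $\Omega$, which is normal to $\partial\OO$ at both ends. If $d$ is its length and $\rho_j$ are the eigenvalues of its linear Poincar\'e map, we put
\begin{equation}
\label{e:mu}
\mu(\gamma):=\frac1{4d}\sum_j\log^+|\rho_j| .
\end{equation}

Fix a ball $B=B(0,R_0)$. For $3\leq k\leq\infty$ let $\Diff^k$ be the set of $C^k$ diffeomorphisms of $\RR^n$ equal to the identity outside $B$. With the $C^k$ topology it is a Baire space. Our main result is

\begin{thm}
\label{t:1}
Let $\OO\subset B$ be an obstacle and $3\leq k\leq\infty$. There is a residual set of $\varphi\in\Diff^k$ for which the obstacle $\varphi(\OO)$ has the following properties.
\begin{enumerate}
\item[(i)] If $k<\infty$ and there is a transversally trapped ray, then \eqref{e:strip} holds for some $L$.
\item[(ii)] If there is a bouncing ball ray $\gamma$, then \eqref{e:strip} holds for every $L>\mu(\gamma)$.
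\end{enumerate}
If $k=\infty$ and a continuous function $\ell$ with $\ell(r)\to+\infty$ as $r\to\infty$ is given, the residual set can be chosen so that in addition:
\begin{enumerate}
\item[(iii)] If there is a transversally trapped ray, then infinitely many resonances satisfy $\Re\lambda>1$, $\Im\lambda>-\ell(\Re\lambda)$.
\end{enumerate}
\end{thm}

Part (ii) comes from a statement about one explicit deformation of an arbitrary obstacle. The ray in it may be degenerate.

\begin{thm}
\label{t:2}
Let $\gamma$ be a bouncing ball ray of an obstacle $\OO$, let $F$ be the function \eqref{e:F}, and put $\OO_t=(\id+t\nabla F)(\OO)$. There is $t_1>0$ such that $\gamma$ is a bouncing ball ray of $\OO_t$ for $|t|\leq t_1$. Let $\mu(t)$ be the corresponding number \eqref{e:mu}. For almost every $t\in(-t_1,t_1)$ and every $L>\mu(t)$, the resonances of $\OO_t$ satisfy
\[
\limsup_{r\to\infty}\ r^{-1}\,\#\{\lambda:\ 1<\Re\lambda<r,\ \Im\lambda>-L\}>0 .
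\]
\end{thm}

\noindent
{\bf Remark:} These theorems do not prove the conjecture for every obstacle. They also say nothing about obstacles whose trapped rays all come arbitrarily close to tangency. The width $L$ in (i) grows with $k$, and for this reason a general ray gives only (iii) when $k=\infty$.

To our knowledge, the conjecture was previously known in two types of situations. In the first there are quasimodes, for instance along a stable periodic ray, and then resonances do converge to the real axis -- see Stefanov--Vodev \cite{SV} and Tang--Zworski \cite{TZ}. In the second the trapped set is completely understood: it is a single periodic ray, as in \cite{Ik83,Ge}, or the obstacle is a union of strictly convex bodies satisfying the no-eclipse condition. For such unions Ikawa \cite{Ik90} treated small balls, Stoyanov \cite{St} small bodies of bounded eccentricity, and Chaubet--Petkov \cite{CP} bodies with real analytic boundaries. For generic obstacles of arbitrary shape with a periodic ray, the Poisson formula gives infinitely many resonances only in the larger regions $\Im\lambda>-\varepsilon\log|\lambda|$ -- see Bardos--Guillot--Ralston \cite{BGR} and Petkov--Stoyanov \cite{PS}. The difficulty with a strip is that exponentially many rays contribute to that formula, and they may cancel.

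We avoid this difficulty by adapting the approach of Xiong \cite{Xi}. Following Zworski \cite{Zw}, he obtains resonances as limits of eigenvalues of an operator with a complex absorbing potential. He compares the two through complex scaling and the Dirichlet-to-Neumann operator of an artificial obstacle, and he moves unwanted eigenvalues by deforming that obstacle. Here the deformation itself supplies the absorption. For $\Im t>0$ the complex obstacle $\OO_t$ absorbs every ray except $\gamma$, and its eigenvalues can be located. The viscosity limit $\Im t\to0+$ is not uniform in the frequency. We replace it by the subharmonicity in $t$ of the distance to the spectrum, taken on a logarithmic scale. For a general ray we use the Dirichlet-to-Neumann operator to turn a large resolvent into an eigenvalue of a nearby complex obstacle, and then return to real obstacles in the same way.

Subharmonic functions of a parameter were introduced into resonance counting by Christiansen \cite{Ch}. Tiny perturbations were used to control resonances by Sj\"ostrand \cite{Sj14}. The logarithmic lower bound in \S\ref{s:real}, and the three lines argument which goes with it, are versions of those of Burq \cite{Bu} and Bony--Burq--Ramond \cite{BBR}.

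\medskip
\noindent
{\bf Example 1. Several bodies.} If $\OO$ is disconnected, a shortest segment joining two different components is a bouncing ball ray. Hence the conjecture holds for a $C^\infty$-generic disconnected obstacle, whatever the shapes and positions of its components. For two strictly convex bodies only finitely many resonances satisfy $\Im\lambda>-L$ when $L<\mu(\gamma)$ \cite{Ik83,Ge}. So the width in (ii) cannot be improved.

\medskip
\noindent
{\bf Example 2. Cavities.} A connected obstacle may have a periodic ray with many reflections inside an open cavity. If this ray has no tangencies and $1$ is not an eigenvalue of its Poincar\'e map, it persists under $C^2$-small deformations. Then (i) applies to a residual subset of a full neighborhood of the obstacle.

\medskip
In \S\ref{s:prelim} we recall complex scaling and introduce the subharmonic function. The absorbing operator attached to a bouncing ball ray is studied in \S\ref{s:abs}. In \S\ref{s:dtn} we produce eigenvalues from a large resolvent, and in \S\ref{s:real} we show that a transversally trapped ray forces the resolvent to be large. Both theorems are proved in \S\ref{s:proof}.

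\medskip
\noindent
{\bf Notation.} Norms without subscripts are $L^2$ norms or the corresponding operator norms. For complex vectors $v\cdot w=\sum v_jw_j$, and transposes $A^T$ are taken with respect to bilinear pairings. We write $x=(x_1,x')$ and $\nabla'=\nabla_{x'}$. The unit normal $\nu$ of $\partial\OO$ points into $\Omega$. We abbreviate $R_B(\lambda)=1_BR(\lambda)1_B$.

\section{Preliminaries}
\label{s:prelim}

\subsection{Complex scaling}
Take $R_1>R_0$ and a smooth nondecreasing function $\chi_\infty$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The vector field $U(x)=\chi_\infty(|x|/R_1)x$ has a symmetric nonnegative derivative, bounded independently of $R_1$. We fix a small $\theta>0$ and put $\Psi=\id+i\theta U$.

We consider $C^3$ maps $\Phi:\overline\Omega\to\CC^n$ which are linear near infinity and for which $D\Phi$ is uniformly close to the derivative of a real diffeomorphism. With $J=\det D\Phi$, define
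\begin{equation}
\label{e:P}
\begin{gathered}
P_\Phi=-\dv(A_\Phi\nabla)+W_\Phi,\\
A_\Phi=(D\Phi)^{-1}(D\Phi)^{-T},\qquad W_\Phi=J^{-\frac12}\dv(A_\Phi\nabla J^{\frac12}).
\end{gathered}
\end{equation}
This is an m-sectorial operator with form domain $H^1_0(\Omega)$, and $W_\Phi$ is bounded. It is the Laplacian on the contour $\Phi(\Omega)$, conjugated by $J^{1/2}$: for holomorphic $f$,
\begin{equation}
\label{e:holo}
P_\Phi(J^{\frac12}f\circ\Phi)=-J^{\frac12}(\Delta f)\circ\Phi .
\end{equation}

We use the following standard facts \cite{SZ,Sj97}; see also \cite[\S2.1]{Xi} and \cite[\S4.5]{DZ}.

\begin{lem}
\label{l:scaling}
Let $\varphi$ be a real $C^3$ diffeomorphism with $\varphi(x)=cx$ for $|x|\geq R_1$, where $c$ is close to $1$. Then the spectrum of $P_{\varphi+i\theta U}$ in $\{\lambda^2:|\arg\lambda|<\theta/2\}$ is discrete, and consists of the squares of the resonances of $\varphi(\OO)$. Moreover $\chi(P_\Psi-\lambda^2)^{-1}\chi=\chi R(\lambda)\chi$ for $\chi\in C_c^\infty(B(0,R_1))$.
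\end{lem}

The form of $P_\Phi$ depends continuously on $\Phi\in C^3$, and isolated eigenvalues persist under small perturbations of a sectorial form \cite{Ka}. Hence, for each open subset $\mathcal U$ of $\{|\arg\lambda|<\theta/2\}$,
\begin{equation}
\label{e:open}
\{\varphi\in\Diff^k:\ \varphi(\OO)\textrm{ has a resonance in }\mathcal U\}\ \textrm{ is open}.
\end{equation}

\subsection{A subharmonic function}
Let $V$ be a real vector field, $P_t=P_{\Phi+tV}$, and $\DD=\{|t|\leq t_1,\ \Im t\geq0\}$. We write $\omega_{t_0}$ for the harmonic measure on $\partial\DD$ seen from an interior point $t_0$. Fix $\Gamma\geq1$ and $C_0>0$, let $\Lambda$ be large, and put $z=\Lambda^2+2i\Lambda\Gamma$.

\begin{lem}
\label{l:sub}
Suppose that $\dist(z,\Spec P_t)\geq2\Lambda\Gamma-C_0$ for $t\in\DD$. Then
\begin{equation}
\label{e:a}
a(t):=-\Gamma\log\frac{\dist(z,\Spec P_t)}{2\Lambda\Gamma}
\end{equation}
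is upper semicontinuous on $\DD$, and
\begin{equation}
\label{e:mean}
a\leq C_0/\Lambda,\qquad a(t_0)\leq\int_{\partial\DD}a\,d\omega_{t_0}.
\end{equation}
For $\xi,\eta,\beta$ in a bounded subset of $\RR$ and $\Lambda\to\infty$:
\begin{enumerate}
\item[(a)] if $(\Lambda+\xi-i\eta)^2\in\Spec P_t$, then $a(t)\geq-\eta-(\xi^2+\eta^2)/(2\Gamma)-o(1)$;
\item[(b)] if $a(t)\geq-\beta$, then $\lambda^2\in\Spec P_t$ for some $\lambda$ with $|\lambda-\Lambda-i\Gamma|\leq\Gamma e^{\beta/\Gamma}+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $P_t$ form a holomorphic family of type (B) \cite[\S VII.4]{Ka}, so $(P_t-z)^{-1}$ is holomorphic in a neighborhood of $\DD$. Its spectral radius is $1/\dist(z,\Spec P_t)$. By Vesentini's theorem \cite{Ve}, the logarithm of the spectral radius of a holomorphic operator valued function is subharmonic. This gives \eqref{e:mean}. Statements (a) and (b) follow from $(\Lambda+\zeta)^2-z=2\Lambda(\zeta-i\Gamma)+\zeta^2$; for (a) we also apply $\log s\leq s-1$ to the square of the quotient in \eqref{e:a}.
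\end{proof}

\section{The absorbing operator}
\label{s:abs}

In this section $\gamma=[0,d]e_1$ is a bouncing ball ray. Near its ends $\OO$ is given by $x_1\leq g_0(x')$ and by $x_1\geq d+g_1(x')$, where $g_j=\frac12x'\cdot G_jx'+O(|x'|^3)$. For small $r_0$ the tube
\[
\mathcal T=\{|x'|<r_0,\ g_0(x')<x_1<d+g_1(x')\}
\]
lies in $\Omega$. On it we also use the coordinates $(\sigma,x')$, $0<\sigma<d$, defined by
\begin{equation}
\label{e:flat}
x_1=\sigma+g(\sigma,x'),\qquad g=(1-\sigma/d)g_0(x')+(\sigma/d)g_1(x').
\end{equation}
We fix $\chi\in C_c^\infty(\{|x'|<r_0\})$ equal to $1$ near $0$, and put $\varrho(x)=\min(1,\dist(x,\gamma))$.

Choose $p=p_1e_1$ and $q=q_1e_1$, with $p_1<0$ and $q_1>d$, so that $[p,q]\setminus\gamma$ lies in the interior of $\OO$. On a large ball we put
\begin{equation}
\label{e:F}
F(x)=\tfrac18\big(|x-p|+|x-q|\big)^2,
\end{equation}
smoothed near $p$ and $q$ inside $\OO$. At infinity the right hand side differs from $|x|^2/2$ by a symbol of order one. We can therefore cut off the difference at a large radius, so that $F=|x|^2/2$ for $|x|\geq R_1$ and the Hessian is close to $I$ in the transition region. This fixes $R_1$.

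Near $\gamma$ we have
\begin{equation}
\label{e:m}
F=F(0)+\tfrac12m(x_1)|x'|^2+O(|x'|^4),\qquad m=\frac{|p-q|^2}{4(x_1-p_1)(q_1-x_1)} .
\end{equation}
Since $(1/m)''<0$, we have $mm''>2(m')^2$. By \eqref{e:m}, for small real $t$ the diffeomorphism $\id+t\nabla F$ fixes $\gamma$ and the tangent planes at its ends. Thus $\gamma$ is a bouncing ball ray of $\OO_t$.

We study
\[
P_t:=P_{\Phi_t},\qquad\Phi_t=\id+t\nabla F+i\theta U,\qquad t\in\DD,
\]
with $t_1$ small. For real $t$, Lemma \ref{l:scaling} identifies its eigenvalues with the squares of the resonances of $\OO_t$. For $\Im t>0$ it is absorbing:

\begin{lem}
\label{l:diss}
There are $c,C_0>0$ such that for $t\in\DD$ and $u\in H^1_0(\Omega)$,
\begin{align*}
\Re\langle P_tu,u\rangle&\geq\tfrac12\|\nabla u\|^2-C_0\|u\|^2,\\
\Im\langle P_tu,u\rangle&\leq C_0\|u\|^2-c\,\Im t\,\big(\|\nabla'u\|^2+\|\varrho\,\partial_1u\|^2\big).
\end{align*}
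In particular $\Spec P_t\subset\{\Im z\leq C_0\}$.
\end{lem}

\begin{proof}
Let $S=|x-p|+|x-q|$, $e_p=(x-p)/|x-p|$ and $e_q=(x-q)/|x-q|$. Where \eqref{e:F} holds, for $\xi\in\RR^n$,
\[
4\,\xi\cdot D^2F\,\xi=\big(\xi\cdot(e_p+e_q)\big)^2+S\Big(\frac{|\xi\wedge e_p|^2}{|x-p|}+\frac{|\xi\wedge e_q|^2}{|x-q|}\Big).
\]
This is positive definite for $x\notin[p,q]$. Near $\gamma$ it is bounded below by a multiple of
\[
\Big|\xi'-\frac{\xi_1x'}{x_1-p_1}\Big|^2+\Big|\xi'+\frac{\xi_1x'}{q_1-x_1}\Big|^2 .
\]
Hence $\xi\cdot D^2F\,\xi\geq c(|\xi'|^2+\varrho^2\xi_1^2)$ on $\overline\Omega$.

The real symmetric matrices $D^2F$ and $DU$ commute, since $D^2F=I$ where $DU\neq0$. In a common orthonormal eigenbasis, $A_{\Phi_t}$ is diagonal with entries $(1+tf+i\theta f')^{-2}$, where $f,f'\geq0$ are their eigenvalues. These entries have real part at least $\frac12$ and imaginary part at most $-c\,f\Im t$. The lemma follows.
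\end{proof}

Next we construct quasimodes. The positivity argument in the proof is a discrete version of one used for doubly characteristic operators by Sj\"ostrand \cite{Sj74}.

\begin{lem}
\label{l:quasi}
If $t_1$ is small, the function $\mu(t)$ of Theorem \ref{t:2} has a continuous nonnegative extension to $\DD$ with the following property. For each $t\in\DD$ with $\Im t>0$ there are $\vartheta\in[0,\pi/d)$ and functions $u_l$ in the domain of $P_t$ such that, as $l\to\infty$ through the integers,
\[
\|u_l\|=1,\qquad\|(P_t-\lambda_l^2)u_l\|=O(l^{1/2}),\qquad\lambda_l=\pi l/d+\vartheta-i\mu(t).
\]
\end{lem}

\begin{proof}
1. Put $b(x_1)=1+tm(x_1)$. By \eqref{e:m}, $y=\Phi_t(x)$ satisfies
\[
y_1=x_1+\tfrac12b'|x'|^2+O(|x'|^4),\qquad y'=bx'+O(|x'|^3).
\]
Let $Y=Y_0+y_1\Xi$ be an $(n-1)\times(n-1)$ matrix, invertible for $y_1\in[0,d]$, such that $Q=\Xi Y^{-1}$ is symmetric. The holomorphic functions $\phi=y_1+\frac12y'\cdot Qy'$ and $\alpha=(\det Y)^{-1/2}$ satisfy
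\begin{equation}
\label{e:wkb}
\nabla\phi\cdot\nabla\phi=1+O(|y'|^4),\qquad2\nabla\phi\cdot\nabla\alpha+\alpha\Delta\phi=O(|y'|).
\end{equation}
In the variable $x$ we have $\phi=x_1+\frac12x'\cdot Mx'+O(|x'|^4)$, where
\[
M=\Theta X^{-1},\qquad X=Y/b,\qquad\Theta=b\,\Xi+b'X .
\]
The same formulas, with vectors in place of matrices, define a complex symplectic evolution in $x_1$ of pairs $(X,\Theta)\in\CC^{2(n-1)}$.

Consider the real quadratic form $h=\Im(\overline X\cdot\Theta)$. With $w=bX'$ we have $\Theta=bw+(b+1)b'X$, and
\[
h'=\Im\Big(\frac b{\bar b}|w|^2+\frac{(b+1)b'}{\bar b}\,\overline w\cdot X+\frac{(b+1)b'}b\,\overline X\cdot w+((b')^2+b'')|X|^2\Big).
\]
This vanishes for real $t$. Expanding in $t$ therefore gives
\[
h'=\Im t\,\Big(2m|w|^2+4m'\Re(\overline w\cdot X)+m''|X|^2+O(|t|)(|w|^2+|X|^2)\Big).
\]
Since $mm''>2(m')^2$, the form $h$ is strictly increasing along nonzero solutions if $\Im t>0$ and $t_1$ is small. Beams travelling in the direction $-e_1$ are described in the same way with $d-x_1$ in place of $x_1$, and $h$ increases along them too.

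2. Define $\PP_t$ as the composition of four maps: the evolution from $0$ to $d$; the reflection $(X,\Theta)\mapsto(X,\Theta+2G_1X)$; the evolution from $d$ back to $0$; and the reflection $(X,\Theta)\mapsto(X,\Theta-2G_0X)$. For real $t$, in the variables $(Y,\Xi)$ these are the free motion and the reflections for $\OO_t$. So $\PP_t$ is then conjugate to the Poincar\'e map of $\gamma$. We define $\mu(t)$ for all $t\in\DD$ by \eqref{e:mu}, using the eigenvalues of $\PP_t$.

Let $\Im t>0$. The reflections preserve $h$, so $h(\PP_tv)>h(v)$ for $v\neq0$. Hence $\PP_t$ has no eigenvalue of modulus one. As $\PP_t$ is symplectic, its spectral subspace $E$ for the eigenvalues outside the unit circle is Lagrangian. For $0\neq v\in E$ the sequence $h(\PP_t^{-j}v)$ decreases strictly to $0$, so $h(v)>0$. Thus $h$ is positive definite on the image of $E$ at every point of the round trip.

Take a basis of $E$ as the columns of the initial matrices $(X,\Theta)$. Then $X$ stays invertible. On the two legs we obtain symmetric matrices $M_\pm(x_1)$ with $\Im M_\pm>0$, and amplitudes $\alpha_\pm(x_1)$, such that
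\begin{gather*}
M_-(d)=M_+(d)+2G_1,\qquad M_+(0)=M_-(0)-2G_0,\\
\alpha_-(d)=\alpha_+(d),\qquad\alpha_-(0)=\tau\alpha_+(0),\qquad\tau^2=\det(\PP_t|_E)^{-1}.
\end{gather*}
Since $|\tau|=e^{-2d\mu(t)}$, the solutions of $\tau e^{2i\lambda d}=1$ are numbers $\lambda_l$ of the stated form.

3. In the coordinates \eqref{e:flat}, with $G(\sigma)=\partial_{x'}^2g(\sigma,0)$, put
\begin{gather*}
\phi_+=\sigma+\tfrac12x'\cdot(M_++G)(\sigma)x',\qquad\phi_-=2d-\sigma+\tfrac12x'\cdot(M_--G)(\sigma)x',\\
u=J^{\frac12}\chi(x')\big(\alpha_+(\sigma)e^{i\lambda_l\phi_+}-\alpha_-(\sigma)e^{i\lambda_l\phi_-}\big).
\end{gather*}
By step 2, $u$ vanishes at $\sigma=0$ and $\sigma=d$. The phases $\phi_\pm$ differ from those of step 1 by smooth terms $O(|x'|^3)$, and the amplitudes by smooth terms $O(|x'|^2)$. By \eqref{e:holo} and \eqref{e:wkb},
\[
|(P_t-\lambda_l^2)u|\leq C(l^2|x'|^3+l|x'|+1)e^{-cl|x'|^2}.
\]
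The cross term in $\|u\|^2$ oscillates in $\sigma$ at frequency $2\pi l/d$ and is negligible, so $\|u\|^2\geq c\,l^{-(n-1)/2}$. Normalizing $u$ completes the proof.
\end{proof}

A quasimode of a non-self-adjoint operator need not be close to an eigenvalue. Here it is, because the absorption confines all approximate solutions to a space of bounded dimension.

\begin{lem}
\label{l:compact}
Fix $t\in\DD$ with $\Im t>0$, and put $K_\Lambda=2\Lambda(P_t-\Lambda^2-2i\Lambda)^{-1}$. For every $\varepsilon>0$ there is $N$ such that, for all large $\Lambda$, $K_\Lambda$ is within $\varepsilon$ in norm of an operator of rank at most $N$.
\end{lem}

\begin{proof}
Let $u=K_\Lambda f$ with $\|f\|=1$. By Lemma \ref{l:diss}, $\|u\|\leq2$, so $\|(P_t-\Lambda^2)u\|\leq6\Lambda$. The same lemma then gives
\begin{equation}
\label{e:apriori}
\|\nabla u\|\leq C\Lambda,\qquad\|\nabla'u\|^2+\|\varrho\,\partial_1u\|^2\leq C\Lambda .
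\end{equation}
Pairing the equation with $\varrho^2\bar u$ we get
\[
\Lambda^2\|\varrho u\|^2\leq C\|\varrho\nabla u\|^2+C\|\varrho\nabla u\|\,\|u\|+C\Lambda\leq C\Lambda .
\]
In particular $u$ differs from $1_{\mathcal T}\chi u$ by $O(\Lambda^{-1/2})$. Since $\nabla'g=O(|x'|)$, the bounds \eqref{e:apriori} also hold on $\mathcal T$ in the coordinates \eqref{e:flat}, which we use from now on.

Let $e_\beta$ be the Hermite basis of $L^2(\RR^{n-1})$, let $e_{\beta,\Lambda}(x')=\Lambda^{(n-1)/4}e_\beta(\Lambda^{1/2}x')$, and put
\[
u_\beta(\sigma)=\int\chi u\,e_{\beta,\Lambda}\,dx'\in H^1_0(0,d).
\]
The bounds above give
\begin{equation}
\label{e:herm}
\sum_\beta(2|\beta|+n-1)\|u_\beta\|^2=\Lambda^{-1}\|\nabla'(\chi u)\|^2+\Lambda\big\||x'|\chi u\big\|^2\leq C .
\end{equation}

By \eqref{e:m}, in the coordinates \eqref{e:flat} the Jacobian and the coefficient of $\partial_\sigma u\,\partial_\sigma v$ in the form of $P_t$ are $1+O(|x'|^2)$, and the mixed coefficients are $O(|x'|)$. We test the equation with $v=\chi e_{\beta,\Lambda}(x')w(\sigma)$, $w\in H^1_0(0,d)$. On this function a factor $x'$ costs $\Lambda^{-1/2}$ and a derivative $\nabla'$ costs $\Lambda^{1/2}$. With \eqref{e:apriori} we obtain
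\[
\Big|\int_0^d(u_\beta'w'-\Lambda^2u_\beta w)\,d\sigma\Big|\leq C_\beta(\|w'\|+\Lambda\|w\|).
\]
For the Fourier sine coefficients $u_{\beta,j}$ of $u_\beta$ this implies
\begin{equation}
\label{e:sine}
\sum_{j\geq1}(\pi j/d-\Lambda)^2|u_{\beta,j}|^2\leq C_\beta .
\end{equation}
Keep only the coefficients with $|\beta|\leq N_1$ and $|\pi j/d-\Lambda|\leq N_2$, and restrict the resulting function to $\mathcal T$. This defines a linear operator in $f$ whose rank is bounded independently of $\Lambda$. By \eqref{e:herm} and \eqref{e:sine} it is within $\varepsilon$ of $K_\Lambda$ if we choose first $N_1$, then $N_2$, and then $\Lambda$ large.
\end{proof}

\begin{lem}
\label{l:eig}
For $t\in\DD$ with $\Im t>0$, the operator $P_t$ has eigenvalues $(\lambda_l+o(1))^2$ as $l\to\infty$.
\end{lem}

\begin{proof}
Put $\Lambda=\Re\lambda_l$ and $w_0=i/(1+\mu(t))$. Lemma \ref{l:quasi} gives $\|(K_\Lambda-w_0)u_l\|\to0$. Apply Lemma \ref{l:compact} with $\varepsilon=|w_0|/4$, and write $K_\Lambda=K'+K''$ with $\operatorname{rank}K'\leq N$ and $\|K''\|\leq\varepsilon$. The functions
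\[
D_l(w)=\det\big(I-(w-K'')^{-1}K'\big),\qquad|w|>2\varepsilon,
\]
are holomorphic and uniformly bounded, and they tend to $1$ as $w\to\infty$, uniformly in $l$. Their zeros are eigenvalues of $K_\Lambda$.

The operator under the determinant equals $(w-K'')^{-1}(w-K_\Lambda)$. It is uniformly bounded, and all but $2N$ of its singular values equal $1$. At $w=w_0$ its smallest singular value tends to $0$. Hence $D_l(w_0)\to0$. By the theorems of Montel and Hurwitz, $D_l$ has zeros $w_l\to w_0$. The corresponding eigenvalues of $P_t$ are $\Lambda^2+2i\Lambda+2\Lambda/w_l=\lambda_l^2+o(\Lambda)$.
\end{proof}

\section{The artificial obstacle and the Dirichlet-to-Neumann operator}
\label{s:dtn}

Now $\OO\subset B$ is any smooth obstacle. As in \cite[\S4]{Xi}, we use an artificial boundary, here $\partial B$, to separate the region where the operator is changed from the rest. The reference operator $P^B$ is the Dirichlet Laplacian on $\Omega_B=\Omega\cap B$. It has $O(r^n)$ eigenvalues below $r^2$.

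\begin{lem}
\label{l:inst}
For $3\leq k<\infty$ there is $M=M(n,k)$ with the following property. Given $\OO$ and $L$, let $|\Im\lambda|\leq L$ and let $\Lambda=\Re\lambda$ be sufficiently large. Suppose that $\lambda$ is not a resonance and that
\begin{equation}
\label{e:large}
\dist(\lambda^2,\Spec P^B)\geq\Lambda^{-n-1},\qquad\|R_B(\lambda)\|\geq\Lambda^M .
\end{equation}
Then there are $V\in C_c^\infty(B;\RR^n)$ with $\|V\|_{C^k}\leq\Lambda^{-2}$, and $t_0\in\CC$ with $|t_0|\leq\frac14$, such that $\lambda^2$ is an eigenvalue of $P_{\Psi+t_0V}$.
\end{lem}

\begin{proof}
We write $s\lesssim s'$ if $s\leq\Lambda^Ns'$ for large $\Lambda$, with $N$ depending only on $n$ and $k$. How large $\Lambda$ must be may depend on $\OO$ and $L$.

1. For $\psi\in H^{1/2}(\partial B)$ let $\EE\psi$ solve $(-\Delta-\lambda^2)u=0$ in $\Omega_B$, with $u=\psi$ on $\partial B$ and $u=0$ on $\partial\OO$. Put
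\[
\NN_0\psi=\partial_r\EE\psi|_{\partial B},\qquad\Pi\psi=\partial_\nu\EE\psi|_{\partial\OO}.
\]
By \eqref{e:large} and elliptic regularity, $\|\EE\|_{H^{1/2}\to H^1}\lesssim1$ and $\|\Pi\|_{H^{1/2}\to C^1}\lesssim1$. Define
\[
\GG:H^{-1/2}(\partial B)\to H^{1/2}(\partial B),\qquad\GG\psi=R(\lambda)(\psi\,dS)|_{\partial B},
\]
and let $\mathsf g$ be its norm. We have $\GG^T=\GG$. Up to sign, $\GG$ is the inverse of the difference of the exterior and interior Dirichlet-to-Neumann operators.

For $f\in L^2(\Omega_B)$ let $v=(P^B-\lambda^2)^{-1}f$, extended by zero. Then $(-\Delta-\lambda^2)v=f+\partial_rv\,dS$ in $\Omega$, so $R(\lambda)f=v-\EE\GG\partial_rv$ in $\Omega_B$. Hence
\begin{equation}
\label{e:g}
\Lambda^M\lesssim1+\mathsf g .
\end{equation}

2. Let $u=R(\lambda)(\psi\,dS)$, extended by zero to $\OO$, and let $R_{\rm free}(\lambda)$ be the outgoing resolvent on $\RR^n$. Then
\[
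u=R_{\rm free}(\lambda)\big(\psi\,dS_{\partial B}-(\Pi\GG\psi)\,dS_{\partial\OO}\big).
\]
This is Green's formula for $\Im\lambda>0$, and it follows in general by continuation. The explicit kernel of $R_{\rm free}$ shows that its cutoff has norm $\lesssim1$ from $H^{-1}$ to $H^1$. Thus
\[
\|\GG\psi\|_{H^{1/2}}\lesssim\|\psi\|_{H^{-1/2}}+\|\Pi\GG\psi\|_{L^2}.
\]
This gives $\mathsf g\lesssim1+\|\Pi\GG\|=1+\|\GG\Pi^T\|$. Using it again with $\psi$ in the range of $\Pi^T$, we find $\mathsf g\lesssim1+\|\Pi\GG\Pi^T\|$.

The operator $\Pi\GG\Pi^T$ has a symmetric kernel $K(x,y)$ on $\partial\OO\times\partial\OO$, with Lipschitz constant $\lesssim\mathsf g$. Let $\kappa=\max|K|=|K(x_+,x_-)|$. If $M$ is large, \eqref{e:g} and the last bound show that $\mathsf g\lesssim\kappa$. So there is $r$, with $r^{-1}\lesssim1$, such that $K$ varies by at most $\kappa/10$ when $x$ and $y$ move within distance $r$ of $x_+$ and $x_-$.

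Take smooth $f_\pm\geq0$ on $\partial\OO$, of integral one, supported in these two neighborhoods, with $\|f_\pm\|_{C^k}\lesssim1$. The symmetric bilinear form
\[
\mathcal B(f,f')=\iint K(x,y)^2f(x)f'(y)\,dS(x)\,dS(y)
\]
satisfies $|\mathcal B(f_+,f_-)|\geq\kappa^2/2$. By polarization, $|\mathcal B(f,f)|\geq\kappa^2$ for $f=f_++f_-$ or for $f=f_+-f_-$. Multiply $f$ by a negative power of $\Lambda$ and extend $f\nu$ to a fixed collar of $\partial\OO$. We obtain a real vector field $V$ with
\begin{equation}
\label{e:V}
\|V\|_{C^k}\leq\Lambda^{-n-4},\qquad\mathsf g^2\lesssim|\mathcal B(V\cdot\nu,V\cdot\nu)| .
\end{equation}

3. The norm of $(P^B-\lambda^2)^{-1}:H^{-1}\to H^1_0$ is $O(\Lambda^{n+3})$. By \eqref{e:V}, the Dirichlet problem for $P_{\id+tV}-\lambda^2$ in $\Omega_B$ is uniquely solvable for complex $|t|\leq1$, with the same bound. Let $\EE_t$ and $\NN_t$ be its solution operator and its Dirichlet-to-Neumann operator on $\partial B$, and put $Z(t)=\NN_t-\NN_0$.

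Near $\partial B$ the function $\EE_t\psi-\EE\psi$ solves the Helmholtz equation, and it vanishes on $\partial B$. Hence $\|Z(t)\|_{H^{1/2}\to H^n}\lesssim1$. It follows that $Z(t):H^{1/2}\to H^{-1/2}$ is a holomorphic family of trace class operators, with trace norm $\lesssim1$.

For real $t$, $\NN_t$ is the Dirichlet-to-Neumann operator for the obstacle $(\id+tV)(\OO)$. The $t$-derivative of the corresponding solution vanishes on $\partial B$ and equals $-(V\cdot\nu)\Pi\psi$ on $\partial\OO$. Green's formula gives Hadamard's formula $Z'(0)=\Pi^T(V\cdot\nu)\Pi$.

Put $D(t)=\det(I+\GG Z(t))$. Then $D(0)=1$ and $\log|D(t)|\leq\|\GG Z(t)\|_{\rm tr}\lesssim\mathsf g$. Suppose that $D$ has no zero in $|t|\leq\frac14$. The Borel--Carath\'eodory inequality gives $|(\log D)''(0)|\lesssim\mathsf g$. On the other hand,
\[
(\log D)''(0)=\tr\GG Z''(0)-\tr\big(\GG Z'(0)\big)^2=\tr\GG Z''(0)-\mathcal B(V\cdot\nu,V\cdot\nu),
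\]
and the first term is $\lesssim\mathsf g$ in modulus. By \eqref{e:V} we get $\mathsf g^2\lesssim\mathsf g$. This contradicts \eqref{e:g} if $M=M(n,k)$ is large. So $D(t_0)=0$ for some $|t_0|\leq\frac14$.

4. Choose $\psi\neq0$ with $\psi=-\GG Z(t_0)\psi$, and put $u=-(P_\Psi-\lambda^2)^{-1}(Z(t_0)\psi\,dS)$. By Lemma \ref{l:scaling}, $u=\psi$ on $\partial B$. The jump relation shows that the radial derivative of $u$ from outside is $\NN_0\psi+Z(t_0)\psi=\NN_{t_0}\psi$. Hence the function equal to $\EE_{t_0}\psi$ in $\Omega_B$ and to $u$ outside $B$ is an eigenfunction of $P_{\Psi+t_0V}$.
\end{proof}

\section{Real deformations of obstacles}
\label{s:real}

We first prove a lower bound for the resolvent on the real axis, using Gaussian beams \cite{Ra}. It is important that the constant does not depend on higher derivatives of the boundary.

\begin{lem}
\label{l:log}
There is $c_0=c_0(n,\delta)>0$ such that, if a smooth obstacle $\OO\subset B$ has a bounded $\delta$-transversal ray, then
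\[
\|R_B(\lambda_*)\|\geq c_0\,\lambda_*^{-1}\log\lambda_*
\]
for a sequence of real $\lambda_*\to+\infty$.
\end{lem}

\begin{proof}
We may assume that the ray starts on $\partial\OO$, and then it stays in the convex hull of $\OO$. Let $0=s_0<s_1<\cdots$ be its reflection times. By \eqref{e:transv}, $s_{j+1}-s_j\geq2\delta$ and the cosines of the angles of incidence are at least $\delta$. The principal curvatures of $\partial\OO$ are at most $1/\delta$ in modulus. Let $\Lambda$ be large and $T=\varepsilon\log\Lambda$.

On the $j$th segment use Euclidean coordinates $(s,y)$, where $s$ is the time along the ray and $y\in\RR^{n-1}$ is transversal. Let the matrices $(Y,\Xi)$ solve $Y'=\Xi$, $\Xi'=0$ between reflections, starting from $(I,iI)$. At each reflection transform them by the linearized billiard map. This is a real symplectic map of norm at most $C(n,\delta)$, and it preserves $Y$ if the transversal frames are related by the reflection. Hence $Y^*\Xi-\Xi^*Y=2iI$, so $\Im(\Xi Y^{-1})=(YY^*)^{-1}$ and $\|Y^{-1}\|\leq\|\Xi\|$. For $s\leq T+\delta$, the norms of $Y$, $\Xi$ and $Y^{-1}$ are therefore at most $e^{C_1T}$, with $C_1=C_1(n,\delta)$.

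We write $O_*(\cdot)$ for bounds with a constant $C_\OO e^{C_2T}$, where $C_2=C_2(n,\delta)$. We fix $\varepsilon=\varepsilon(n,\delta)$ so small that these finitely many constants are $O(\Lambda^{1/100})$.

Put $\phi_j=s+\frac12y\cdot\Xi Y^{-1}y$ and $\alpha_j=(\det Y)^{-1/2}$. We consider them on the part of the tube $|y|<\Lambda^{-2/5}$ which lies in $\Omega$ between the two reflections. By \eqref{e:transv}, the ends of this region are graphs over $y$, with derivatives bounded uniformly in $j$. On $\partial\OO$ near $x(s_j)$ we have
\[
\phi_{j-1}-\phi_j=O_*(|y|^3),\qquad\alpha_{j-1}-\alpha_j=O_*(|y|).
\]
Regard these differences as functions of $y$, multiply them by a cutoff in $s$ equal to $1$ near $s_j$ and supported in $|s-s_j|<\delta/2$, and add them to $\phi_j$ and $\alpha_j$. The phases and amplitudes now agree exactly on $\partial\OO$. The eikonal and transport equations \eqref{e:wkb} hold with errors $O_*(|y|^3)$ and $O_*(|y|)$. Moreover $\Im\phi_j=O_*(|y|^2)$ and $|y|^2=O_*(\Im\phi_j)$.

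Fix $0\neq\psi\in C_c^\infty((-\delta/2,\delta/2))$, and $\chi_0\in C_c^\infty(\RR)$ equal to $1$ near $0$. With $\tau$ denoting time, put
\[
u(\tau,x)=\Lambda^{\frac{n-1}4}\sum_j(-1)^j\alpha_j\,\chi_0(\Lambda^{\frac9{10}}\Im\phi_j)\,\psi(\tau-\Re\phi_j)\,e^{i\Lambda(\phi_j-\tau)} .
\]
For $\delta\leq\tau\leq T$ this function vanishes on $\partial\OO$, is supported in $B$, and satisfies
\[
\|(\partial_\tau^2-\Delta)u(\tau)\|=O_*(\Lambda^{1/2}).
\]
At each time at most two terms are nonzero. Since $|\det Y|^{-2}=\det\Im(\Xi Y^{-1})$, the Gaussian integral in $y$ does not depend on $s$. Thus $\|u(\tau)\|$ and $\|(\partial_\tau+i\Lambda)u(\tau)\|$ are at most $C$, and $\|u(\tau)\|\geq c$ when $|\tau-s_j|>3\delta/5$ for all $j$. Here and below $c$ and $C$ depend only on $n$ and $\delta$, and $\Lambda$ is large.

Let $w=\chi_1(\tau/T)u$, where $\chi_1\in C_c^\infty((0,1))$ equals $1$ on $[\frac14,\frac34]$. In $L^2(\RR\times\Omega)$ we have
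\[
\|w\|\geq cT^{\frac12},\qquad\|(\partial_\tau+i\Lambda)w\|\leq CT^{\frac12},\qquad\|(\partial_\tau^2-\Delta)w\|\leq C\Lambda T^{-\frac12}.
\]
Put $\widehat w(\lambda)=\int e^{i\lambda\tau}w\,d\tau$. By Plancherel's theorem there is a real $\lambda_*$, with $|\lambda_*-\Lambda|\leq C$, such that $\widehat w(\lambda_*)\neq0$ and
\[
\|(-\Delta-\lambda_*^2)\widehat w(\lambda_*)\|\leq C\Lambda T^{-1}\|\widehat w(\lambda_*)\| .
\]
This function is supported in $B$ and satisfies the Dirichlet condition. So $\widehat w(\lambda_*)=R_B(\lambda_*)(-\Delta-\lambda_*^2)\widehat w(\lambda_*)$, and $\|R_B(\lambda_*)\|\geq T/(C\Lambda)$.
\end{proof}

We can now create a resonance by a small real deformation.

\begin{lem}
\label{l:create}
For $3\leq k<\infty$ and $\delta>0$ there is $L=L(n,k,\delta)$ with the following property. Suppose that a smooth obstacle $\OO\subset B$ has a bounded $\delta$-transversal ray. Then for all $N\geq1$ and $\varepsilon>0$ there is $V_0\in C_c^\infty(B;\RR^n)$, with $\|V_0\|_{C^k}<\varepsilon$, such that $(\id+V_0)(\OO)$ has a resonance with $\Re\lambda>N$ and $\Im\lambda>-3L$.
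\end{lem}

\begin{proof}
Put $L=\max(1,6(M+2)/c_0)$, with $M$ and $c_0$ from Lemmas \ref{l:inst} and \ref{l:log}. We may assume that $\OO$ itself has no such resonance, since otherwise we take $V_0=0$.

Let $\lambda_*$ be a large number from Lemma \ref{l:log}, and put $\eta=L/(2(M+2)\log\lambda_*)$. By the bound on the number of eigenvalues of $P^B$, we can choose $\xi_\pm$ with $L\leq\pm(\xi_\pm-\lambda_*)\leq2L$ at distance at least $\lambda_*^{-n-1}$ from $\sqrt{\Spec P^B}$. The function $R_B$ is holomorphic near the rectangle $[\xi_-,\xi_+]+i[-L,\eta]$. The first condition in \eqref{e:large} holds on its bottom and vertical sides.

Suppose that $\|R_B\|\leq\lambda_*^{M+1}$ on these three sides. On the top side the spectral theorem gives $\|R_B\|\leq1/(\lambda_*\eta)$. The rectangle contains the lower half disc of radius $L$ centered at $\lambda_*+i\eta$. So the harmonic measure of the three sides, seen from $\lambda_*$, is at most $\frac4\pi\arctan(\eta/L)\leq2\eta/L$. Hence
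\[
\log\big(\lambda_*\eta\|R_B(\lambda_*)\|\big)\leq(2\eta/L)(M+2)\log\lambda_*=1 .
\]
This says that $\|R_B(\lambda_*)\|\leq2e(M+2)L^{-1}\lambda_*^{-1}\log\lambda_*$, which contradicts Lemma \ref{l:log}.

Thus \eqref{e:large} holds at some $\lambda$ with $|\Im\lambda|\leq L$ and with $\Lambda=\Re\lambda$ as large as we please. Let $V$ and $t_0$ be given by Lemma \ref{l:inst}. Changing both signs if necessary, we may assume that $\Im t_0\geq0$. If $t_0$ is real we take $V_0=t_0V$.

Otherwise we apply Lemma \ref{l:sub} to $P_t=P_{\Psi+tV}$, with $t_1=1$ and $\Gamma=10L$. For $\|u\|=1$ and $|t|\leq1$ we have
\[
\Re\langle P_tu,u\rangle\geq\tfrac12\|\nabla u\|^2-C,\qquad\Im\langle P_tu,u\rangle\leq C+C\Lambda^{-2}\|\nabla u\|^2 ,
\]
because $\Im A_\Psi\leq0$ and $\|V\|_{C^3}\leq\Lambda^{-2}$. So the points of $\Spec P_t$ of modulus at most $2\Lambda^2$ have bounded imaginary part, and the hypothesis of that lemma holds.

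By part (a), $a(t_0)\geq-1.05L-o(1)$. Since $|t_0|\leq\frac14$, we have $\omega_{t_0}([-1,1])\geq\frac12$. By \eqref{e:mean} there is a real $t\in[-1,1]$ with $a(t)\geq-2.2L$. By part (b) and Lemma \ref{l:scaling}, the obstacle $(\id+tV)(\OO)$ has a resonance at bounded distance from $\Lambda$, with imaginary part at least $-10L(e^{0.22}-1)-o(1)>-3L$. We take $V_0=tV$.
\end{proof}

\section{Proof of genericity}
\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Let $P_t$ be the operator of \S\ref{s:abs} and fix an integer $\Gamma\geq1$. For $l\geq l_0$, with $l_0$ large, let $a_l$ be the function \eqref{e:a} with $\Lambda=\pi l/d$. By Lemma \ref{l:diss}, Lemma \ref{l:sub} applies, and $a_l\leq C/l$. By Lemma \ref{l:eig} and Lemma \ref{l:sub}(a), at each interior point $t_0$ of $\DD$,
\[
\liminf_{l\to\infty}a_l(t_0)\geq-\mu(t_0)-C_1/\Gamma,\qquad C_1=\tfrac12\big(\pi^2/d^2+\max_\DD\mu^2\big).
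\]
On $\partial\DD$ put
\[
\bar a(t)=\limsup_{N\to\infty}\frac1N\sum_{l=l_0}^Na_l(t)\leq0 .
\]
We average \eqref{e:mean} over $l$ and use Fatou's lemma for functions bounded above. Dropping the nonpositive integral over the arc, we obtain
\[
\int_{-t_1}^{t_1}\bar a\,d\omega_{t_0}\geq-\mu(t_0)-C_1/\Gamma .
\]
In particular $\bar a$ is integrable with respect to $\omega_{t_0}$ on the interval. Let $t_0=t+i\varepsilon$ and $\varepsilon\to0+$. For almost every $t$ the left hand side tends to $\bar a(t)$, by Fatou's theorem on boundary values of Poisson integrals. Since $\mu$ is continuous,
\begin{equation}
\label{e:ae}
\bar a(t)\geq-\mu(t)-C_1/\Gamma\qquad\textrm{for almost every }t\in(-t_1,t_1).
\end{equation}

Fix $t$ such that \eqref{e:ae} holds for all integers $\Gamma$, and let $\mu(t)<\beta<L$. Choose $\Gamma$ so large that
\[
\mu(t)+C_1/\Gamma<\beta,\qquad\Gamma(e^{\beta/\Gamma}-1)<L .
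\]
The set of $l$ with $a_l(t)\geq-\beta$ has positive upper density, since otherwise $\bar a(t)\leq-\beta$. For each large $l$ in this set, Lemma \ref{l:sub}(b) and Lemma \ref{l:scaling} give a resonance of $\OO_t$ with $\Im\lambda>-L$, at bounded distance from $\pi l/d$. A given resonance arises from a bounded number of values of $l$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
For $j\in\mathbb N$ let $\mathcal A_j$ be the set of $\varphi\in\Diff^k$ such that $\varphi(\OO)$ has a bounded $1/j$-transversal ray. For rational $q\geq0$ let $\mathcal A_{j,q}$ be the set of $\varphi$ such that $\varphi(\OO)$ has a $1/j$-transversal bouncing ball ray $\gamma$ with $\mu(\gamma)\leq q$.

These sets are closed. Indeed, let $\varphi_i\to\varphi$ and take rays starting on the boundary. They stay in $B$ and their reflection times are $2/j$-separated. A subsequence therefore converges locally uniformly, together with its reflection points and directions. The unique nearest point property passes to the limit \cite[Theorem 4.13]{Fe}, and the distance functions converge in $C^1$ on compact subsets of $\{0<\dist<1/j\}$. So the limit is a ray satisfying \eqref{e:transv}. For bouncing ball rays the Poincar\'e maps converge as well.

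Let $\mathcal U(L,N)$ be the set of $\varphi$ such that $\varphi(\OO)$ has a resonance with $\Re\lambda>N$ and $\Im\lambda>-L$. By \eqref{e:open} it is open for all $N\geq N(L)$. We use the following observation. If $\mathcal A$ is closed and $\mathcal U$ is an open set whose closure contains the interior of $\mathcal A$, then $\mathcal U\cup(\Diff^k\setminus\mathcal A)$ is open and dense. Since smooth diffeomorphisms are dense in $\Diff^k$, it is enough to approximate the smooth elements of $\mathcal A$ by elements of $\mathcal U$.

(i) Let $k<\infty$ and $L_j=3L(n,k,1/j)$. For smooth $\varphi\in\mathcal A_j$ we apply Lemma \ref{l:create} to $\varphi(\OO)$. The maps $(\id+V_0)\circ\varphi$ lie in $\mathcal U(L_j,N)$ and approximate $\varphi$ in $C^k$. Hence
\[
\bigcap_j\ \bigcap_{N\geq N(L_j)}\big(\mathcal U(L_j,N)\cup(\Diff^k\setminus\mathcal A_j)\big)
\]
is residual, and its elements satisfy (i).

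(ii) Let $q<q'$ be rational and let $\varphi\in\mathcal A_{j,q}$ be smooth. We apply Theorem \ref{t:2} to $\varphi(\OO)$. Take $\chi_B\in C_c^\infty(B)$ equal to $1$ near $\varphi(\OO)$. Since $\mu(t)$ is continuous and $\mu(0)\leq q$, for almost every small $t$ the map $(\id+t\chi_B\nabla F)\circ\varphi$ lies in $\mathcal U(q',N)$ for all $N$. These maps tend to $\varphi$ in $C^\infty$ as $t\to0$. The intersection of the sets $\mathcal U(q',N)\cup(\Diff^k\setminus\mathcal A_{j,q})$ over $j,q,q',N$ is therefore residual, and its elements satisfy (ii).

(iii) We may assume that $\ell(r)\leq\log r$ for large $r$. For large $N$, the set $\mathcal U_N$ of $\varphi$ with a resonance in $\{\Re\lambda>N,\ \Im\lambda>-\ell(\Re\lambda)\}$ is open. A neighborhood of a point in $\Diff^\infty$ contains a $C^{k'}$ neighborhood for some finite $k'\geq3$. Choose $N'\geq N$ so that $\ell(r)>3L(n,k',1/j)$ for $r>N'$. Lemma \ref{l:create}, applied with $k'$ and $N'$, shows that $\mathcal A_j$ lies in the closure of $\mathcal U_N$. We conclude as in (i), and intersect the resulting residual set with the one from (ii).
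\end{proof}

\end{document}
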